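\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\x}{\boldsymbol x}
\newcommand{\y}{\boldsymbol y}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

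\title{Wegner estimates and localization for multi-particle Poisson Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Wegner estimate for Schr\"odinger operators with a repulsive Poisson potential in dimension $d\ge2$. It holds at all energies, at every density of impurities, and for any number of interacting particles. The impurity potential is $C^1$ and decreases outward near the edge of its support. As a first consequence, the integrated density of states of the Poisson Hamiltonian is continuous on the whole real line, and for $d\ge3$ it is locally Lipschitz up to a logarithmic factor. As a second consequence, the multi-particle Poisson Hamiltonian, with a bounded finite range interaction of arbitrary sign, exhibits Anderson localization and strong dynamical localization at the bottom of its spectrum. The proof rests on the existence of finite clusters of impurities whose expansion raises every eigenvalue below a given energy.
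\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2010).} Primary 82B44; Secondary 47B80, 60H25, 81Q10.

\medskip
\noindent\textbf{Keywords.} Poisson Hamiltonian, Wegner estimate, integrated density of states, multi-particle localization, multiscale analysis, unique continuation.

\tableofcontents

\section*{Introduction}

The multi-particle Poisson Hamiltonian models $n$ interacting electrons in an amorphous medium, made of identical impurities placed at the points of a Poisson process. All of its randomness lies in the positions of the impurities. Unlike the alloy-type Anderson Hamiltonian, it has no random coupling constants on which it depends monotonically.

Localization for a fixed number of interacting particles was first established on the lattice, by Chulaevsky and Suhov \cite{CS} and by Aizenman and Warzel \cite{AW}. The continuum was treated by Chulaevsky, Boutet de Monvel and Suhov \cite{CBS}, and then by Klein and Nguyen \cite{KN}, whose bootstrap multiscale analysis gave finite multiplicity of eigenvalues and sub-exponential dynamical localization. Fauser and Warzel \cite{FW} and Chulaevsky \cite{Ch2} admitted interactions of infinite range and improved the decay estimates. All these works concern potentials with regularly distributed coupling constants. They rest on a Wegner estimate, or on the spectral averaging behind it.

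To our knowledge no such estimate has been available for the Poisson Hamiltonian in dimension $d\ge2$, even for one particle, unless the impurities carry additional random couplings as in \cite{CH}. One-particle localization was proved by Stolz \cite{St} for $d=1$, and by Germinet, Hislop and Klein \cite{GHK} at the bottom of the spectrum in every dimension. The latter work uses the method of Bourgain and Kenig \cite{BK} (see \cite{GK2,LLZ} for later developments). There the Wegner estimate is replaced by a much weaker bound, proved scale by scale and only in the region of localization. The resulting bound on the probability that a box of side $L$ is bad decays more slowly than $L^{-d}$. This is too weak for the induction on the number of particles, in which a box has to be good at about $L^d$ energies at once, one for each state of a second particle. The regularity of the integrated density of states has also remained open. The general log-H\"older bound of Bourgain and Klein \cite{BKl} is for bounded potentials and $d\le3$, and for $d\ge4$ we know of no proof even of continuity at all energies.

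In this article we prove a Wegner estimate for the $n$-particle Poisson Hamiltonian at all energies (Theorem~\ref{thmW}). For one particle it gives the modulus of continuity $\eps|\log\eps|^d$ for the integrated density of states when $d\ge3$, and a nearly H\"older modulus when $d=2$ (Theorem~\ref{thmIDS}). We then deduce Anderson localization, finite multiplicity of eigenvalues, decay of eigenfunction correlations and strong dynamical localization for any number of particles (Theorem~\ref{thmloc}). The interaction may be attractive. As far as we know, the dynamical bound is new even for one particle.

The main definitions and results are in Section~\ref{secmain}, and the Wegner estimates are proved in Section~\ref{secW}. Section~\ref{sectool} collects the tools for the multiscale analysis, Section~\ref{secinit} provides its initial step, and Section~\ref{secMSA} carries it out. Localization is derived in Section~\ref{secloc}. Appendix~\ref{appspec} identifies the spectrum, and Appendix~\ref{appUCP} contains a unique continuation principle.

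The idea behind the Wegner estimate is the following. Moving an impurity raises the potential on one side and lowers it on the other, so the effect on an eigenvalue has no definite sign. Suppose, however, that finitely many impurities lie near a sphere and all move outward. Then the potential increases on a closed shell, and it can decrease only inside that shell. If further impurities make the potential inside very large, then every eigenfunction of bounded energy has much less mass inside the shell than on it. Hence \emph{every} eigenvalue of bounded energy increases (Lemma~\ref{lemmono}). Such clusters have a fixed positive probability, so they occur with positive density. Unique continuation shows that no eigenfunction can avoid them all.

Derivatives with respect to impurity positions were used by Klopp, Loss, Nakamura and Stolz \cite{KLNS} to obtain a Wegner estimate for the random displacement model near the bottom of the spectrum. Our clusters act much like the single site potentials of the random breather model \cite{NTTV}. The passage from unique continuation to a Wegner estimate follows the pattern of \cite{RV,Kl,KN}, and the spectral shift bound comes from \cite{HKNSV}. Since the Poisson potential is unbounded, the unique continuation bounds used in those papers lose too much in low dimension. We use instead a Carleman estimate involving the gradient of the potential, in the spirit of Kukavica \cite{Ku} and Bakri \cite{Ba}, with a weight adapted to the impurities. The multiscale analysis is a short variant of the one in \cite{KN}. It uses the partially and fully interactive boxes of \cite{CS}, the Hausdorff distance of \cite{AW}, and a growing number of bad boxes as in \cite{GK1}. It passes from a single energy to an energy interval in the spirit of \cite{ETV,Ch1}.

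Our results have the following limitations. We require more of the impurity potential than \cite{GHK} does. The argument needs continuously distributed positions, so it says nothing about Bernoulli alloys. As in \cite{KN}, the number of particles is fixed, the interval of localization depends on it, and dynamical localization is expressed in the Hausdorff distance.

\section{Main definitions and results}\label{secmain}

Throughout, $d\ge2$. We write $|x|$ for the Euclidean norm and $\norm x$ for the maximum norm of a vector, and $B(x,r)$ for the open Euclidean ball. Points of $\R^{nd}$ are written $\x=(x_1,\dots,x_n)$.

\begin{definition}\label{defmodel}
The $n$-particle Poisson Hamiltonian is the operator
\begin{equation}
H^{(n)}=H^{(n)}_X=-\Delta+\sum_{j=1}^nV_X(x_j)+U(\x)\qquad\text{on }L^2(\R^{nd}),
\end{equation}
where:
\begin{enumerate}[(i)]
\item $X$ is a Poisson process on $\R^d$ of constant intensity $\nu>0$, and $V_X(x)=\sum_{\xi\in X}u(x-\xi)$.
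\item The impurity potential $u\in C^1(\R^d)$ is nonnegative, not identically zero, and vanishes for $|x|\ge1$. It decreases outward near the edge of its support: with $h(v)=\max\{v\cdot x: x\in\supp u\}$, there is $\delta_0\in(0,1]$ such that
\begin{equation}\label{edge}
v\cdot\nabla u(x)\le0\qquad\text{whenever }|v|=1\text{ and }v\cdot x\ge h(v)-\delta_0 .
\end{equation}
\item $U(\x)=\sum_{i<j}\widetilde U(x_i-x_j)$, where $\widetilde U$ is real, even, bounded and measurable, and $\widetilde U(x)=0$ for $\norm x>r_0$.
\end{enumerate}
\end{definition}

\begin{remarks}
(i) Condition \eqref{edge} holds if $u$ is radial and nonincreasing near the outer edge of its support. It does not restrict $u$ further inside. The radius $1$ is a choice of the unit of length.

(ii) The potential is locally bounded and bounded below, so $H^{(n)}$ is essentially self-adjoint on $C_c^\infty$. Its spectrum is almost surely $[\cE_n,\infty)$, where $\cE_n=\inf\sigma(-\Delta+U)\le0$; see Appendix~\ref{appspec}. If $\widetilde U\ge0$, then $\cE_n=0$.
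\end{remarks}

For $x\in\Z^d$, $\x\in\Z^{nd}$ and $L\in\N$, the one-particle and $n$-particle boxes of \emph{radius} $L$ are
\[
\Lambda_L(x)=\{y\in\R^d:\norm{y-x}<L\},\qquad \bL_L(\x)=\prod_{j=1}^n\Lambda_L(x_j).
\]
We write $\one_S$ for the indicator function of $S$ and set $\chi_{\x}=\one_{\bL_1(\x)}$. The Hausdorff distance is
\[
d_H(\x,\y)=\max\Bigl\{\max_i\min_j\norm{x_i-y_j},\ \max_j\min_i\norm{x_i-y_j}\Bigr\}\ \ge\ \norm\x-\norm\y .
\]
The letters $C,c$ denote positive constants that may change from line to line. They depend only on $d,u,\nu,\widetilde U$, the number of particles, and the upper bound $E_+$ on the energy when there is one.

\begin{theorem}\label{thmloc}
For every $N\in\N$ there exist $E_N>\cE_N$ and $M_N>0$ such that the following holds for $H=H^{(N)}$ on the interval $I_N=[\cE_N,E_N)$.
\begin{enumerate}[(i)]
\item With probability one:
\begin{enumerate}[(a)]
\item \emph{(Anderson localization)} The spectrum of $H$ in $I_N$ is pure point. If $E\in I_N$ and $H\psi=E\psi$, then
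\[
\norm{\chi_{\x}\psi}\le C_{X,E}\norm\psi e^{-M_N\norm\x}\qquad\text{for all }\x\in\Z^{Nd}.
\]
\item \emph{(Finite multiplicity)} Every eigenvalue in $I_N$ has finite multiplicity.
\end{enumerate}
\item For every $\zeta\in(0,1)$ there is $C_\zeta<\infty$ such that for all $\x,\y\in\Z^{Nd}$:
\begin{enumerate}[(a)]
\item \emph{(Dynamical localization)} With the supremum taken over Borel functions,
\begin{equation}\label{dynloc}
\E\Bigl\{\sup_{|f|\le1}\norm{\chi_{\x}f(H)\one_{I_N}(H)\chi_{\y}}\Bigr\}\le C_\zeta\,e^{-d_H(\x,\y)^\zeta}.
\end{equation}
\item \emph{(Decay of eigenfunction correlations)} With the supremum taken over $E\in I_N$ and normalized $\phi,\psi\in\ker(H-E)$,
\begin{equation}\label{corr}
\E\bigl\{\sup\norm{\chi_{\x}\phi}\norm{\chi_{\y}\psi}\bigr\}\le C_\zeta\,e^{-d_H(\x,\y)^\zeta}.
\end{equation}
\end{enumerate}
\end{enumerate}
\end{theorem}

For a box $\bL=\bL_L(\x)$ we let $H_{\bL}$ be the restriction of $H^{(n)}$ to $\bL$ with Dirichlet boundary condition, and we put $R_{\bL}(z)=(H_{\bL}-z)^{-1}$. This operator depends only on the points of $X$ in $\bigcup_j\Lambda_{L+1}(x_j)$.

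The density of states measure of $H^{(1)}$ is the vague limit, as $L\to\infty$, of the measures $(2L)^{-d}\,\E\tr\one_{(\cdot)}(H_{\Lambda_L(0)})$; see \cite{PF}. Its distribution function $\mathcal N$ is the integrated density of states. For $0<\eps\le\frac1{100}$ and $c>0$ we set
\begin{equation}\label{modulus}
\omega_c(\eps)=\begin{cases}\eps\,|\log\eps|^d&\text{if }d\ge3,\\[2pt]
\exp\bigl(-c\,|\log\eps|/\log|\log\eps|\bigr)&\text{if }d=2.\end{cases}
\end{equation}

\begin{theorem}\label{thmIDS}
For every $E_+>0$ there are $C,c>0$ such that
\[
\mathcal N(E+\eps)-\mathcal N(E-\eps)\le C\,\omega_c(\eps)\qquad\text{for all }E\le E_+\text{ and }0<\eps<\tfrac1{100}.
\]
In particular $\mathcal N$ is continuous on $\R$, and for $d\ge3$ it is locally H\"older continuous of every order less than one.
\end{theorem}

Theorem~\ref{thmloc} will follow from a statement about finite volumes.

\begin{definition}
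Let $\Gamma=\Gamma_L(\x)$ be the indicator function of the boundary layer $\{\y:L-1<\norm{\y-\x}<L\}$. We set
\[
g_L(\x,E)=\norm{\chi_{\x}R_{\bL_L(\x)}(E)\,\Gamma},
\]
with $g_L(\x,E)=\infty$ if $E\in\sigma(H_{\bL_L(\x)})$. The box $\bL_L(\x)$ is $(m,E)$-regular if $g_L(\x,E)\le e^{-mL}$.
\end{definition}

\begin{theorem}[Multiscale analysis]\label{thmMSA}
For every $N\in\N$ there exist $\kappa\in(0,1]$, $m>0$, and scales $L_k\uparrow\infty$ with $\log L_{k+1}/\log L_k\to1$, such that for every $\zeta\in(0,1)$ and all sufficiently large $k$:
\begin{enumerate}[(i)]
\item For all $n\le N$, $\x\in\Z^{nd}$ and $E\le\cE_n+\kappa$,
\[
\P\{\bL_{L_k}(\x)\text{ is not }(m,E)\text{-regular}\}\le e^{-L_k^\zeta}.
\]
\item Let $\x,\y\in\Z^{Nd}$ with $d_H(\x,\y)\ge2L_k+2$. With probability at least $1-e^{-L_k^\zeta}$, for every $E\in[\cE_N,\cE_N+\frac\kappa2]$ at least one of the boxes $\bL_{L_k}(\x)$ and $\bL_{L_k}(\y)$ is $(m,E)$-regular.
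\end{enumerate}
\end{theorem}

\section{Wegner estimates}\label{secW}

\subsection{The Wegner estimates}

Given a box $\bL_L(\x)$ and $q\in\{1,\dots,n\}$, we write $\Lambda_q=\Lambda_L(x_q)$ and $\Lambda_q^+=\Lambda_{L+1}(x_q)$. We denote by $\E_q$ and $\P_q$ the expectation and probability with respect to $X\cap\Lambda_q^+$, the remaining points being held fixed.

\begin{theorem}\label{thmW}
Let $n\in\N$ and $E_+>0$. There are $C,c>0$ such that for every $n$-particle box $\bL=\bL_L(\x)$, every $q$, every configuration outside $\Lambda_q^+$, and all $E\le E_+$ and $0<\eps\le\frac1{100}$,
\begin{equation}\label{wegner}
\E_q\bigl\{\tr\one_{[E-\eps,E+\eps]}(H_{\bL})\bigr\}\le C\,L^{(n+1)d}\bigl(\omega_c(\eps)+e^{-cL^d}\bigr).
\end{equation}
If $n=1$, the factor $L^{2d}$ can be replaced by $L^d$.
\end{theorem}

A term like $e^{-cL^d}$ is unavoidable, because the box may contain no impurity.

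We will often use the following bound. By the Feynman--Kac formula the kernel of $e^{-H_{\bL}}$ is at most $e^{\norm U_\infty}$. Since $\one_{(-\infty,E]}(\lambda)\le e^{E-\lambda}$, for every measurable set $S$ we get
\begin{equation}\label{heat}
\tr\bigl(\one_S\one_{(-\infty,E]}(H_{\bL})\bigr)\le e^{E+\norm U_\infty}|S| .
\end{equation}
The same holds for $H^{(n)}$. In particular, $H_{\bL}$ has at most $CL^{nd}$ eigenvalues below $E_++1$.

\begin{corollary}\label{corW}
Let $\x,\y\in\Z^{nd}$ with $d_H(\x,\y)\ge2L+2$. The probability that $H_{\bL_L(\x)}$ and $H_{\bL_L(\y)}$ have eigenvalues $\lambda,\lambda'\le E_+$, respectively, with $|\lambda-\lambda'|\le\eps$ is at most $CL^{(2n+1)d}(\omega_c(\eps)+e^{-cL^d})$.
\end{corollary}

\begin{proof}
After exchanging $\x$ and $\y$ if necessary, there is $q$ such that $\Lambda_{L+1}(x_q)$ meets none of the boxes $\Lambda_{L+1}(y_j)$. Fix $X$ outside $\Lambda_{L+1}(x_q)$. This determines $H_{\bL_L(\y)}$, and we apply \eqref{wegner} at each of its at most $CL^{nd}$ eigenvalues $\lambda'\le E_+$.
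\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmIDS}]
Take $n=1$ in Theorem~\ref{thmW}, divide by $(2L)^d$, and let $L\to\infty$. By vague convergence, the density of states measure of the open interval $(E-\eps',E+\eps')$ is at most $C\omega_c(\eps')$. Now let $\eps'\downarrow\eps$.
\end{proof}

\subsection{Expanding clusters}

The function $W$ in the next lemma is the rate of change of the potential when impurities at $\xi_1,\dots,\xi_k$ move with velocities $v_1,\dots,v_k$.

\begin{lemma}\label{lemshell}
There exist $a>1$, $a'\in(a,a+1)$, $c_0>0$, unit vectors $v_1,\dots,v_k$, and disjoint open balls $B_1,\dots,B_k\subset B(0,a+2)$ with the following property. For every choice of $\xi_i\in B_i$, the function
\begin{equation}\label{defW}
W(x)=-\sum_{i=1}^kv_i\cdot\nabla u(x-\xi_i)
\end{equation}
satisfies $W(x)\ge0$ for $|x|\ge a$, and $W(x)\ge c_0$ for $a\le|x|\le a'$.
\end{lemma}

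\begin{proof}
Let $a=18/\delta_0$, and fix a unit vector $v$. There is a point $x$ with $u(x)>0$ and $v\cdot x>h(v)-\delta_0/2$. Along the ray from $x$ in the direction $v$, the function $u$ eventually vanishes. So there is $p\in\supp u$ with
\[
v\cdot p\ge h(v)-\tfrac{\delta_0}2\qquad\text{and}\qquad v\cdot\nabla u(p)<0 .
\]
Put $z(v)=av-p$. We claim that
\begin{equation}\label{sign}
-v\cdot\nabla u(x-\xi)\ge0\qquad\text{if }|x|\ge a\text{ and }|\xi-z(v)|<\tfrac{\delta_0}4 .
\end{equation}
We may assume that $w=x-\xi\in\supp u$. The vector $t=x-av=w-p+(\xi-z(v))$ has $|t|\le3$. From $a^2\le|x|^2=a^2+2a\,v\cdot t+|t|^2$ we get $v\cdot t\ge-9/(2a)=-\delta_0/4$. Hence
\[
v\cdot w=v\cdot t+v\cdot p-v\cdot(\xi-z(v))\ge h(v)-\delta_0,
\]
and \eqref{sign} follows from \eqref{edge}.

At $x=av$ and $\xi=z(v)$ the left side of \eqref{sign} is strictly positive. By continuity it is bounded below by a positive constant for $x\in B(av,s(v))$ and $\xi\in B(z(v),s(v))$, for some $s(v)\in(0,\delta_0/4)$. Finitely many of the balls $B(av_i,s(v_i))$ cover the sphere $|x|=a$, and hence also a shell $a\le|x|\le a'$. It remains to choose disjoint balls $B_i\subset B(z(v_i),s(v_i))$.
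\end{proof}

For $\psi\in L^2(\bL)$, let $\rho_j$ be the $j$-th marginal of $|\psi|^2$, that is, its integral over all the variables except $x_j$. We extend $\rho_j$ by zero to $\R^d$. We set
\[
C_0=k\norm{\nabla u}_\infty,\qquad M_0=\frac{C_0+1}{c_0(a'-a)^2},\qquad M=E_++1+\norm U_\infty+M_0 .
\]

\begin{lemma}\label{lemmono}
Let $y\in\R^d$ and suppose that $V_X\ge M$ on $B(y,a')$. Let $W$ be as in Lemma~\ref{lemshell}. If $H_{\bL}\psi=\lambda\psi$ with $\lambda\le E_++1$, then for every $j$
\[
\int W(x-y)\rho_j(x)\,dx\ \ge\ \int_{B(y,a)}\rho_j\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the radial Lipschitz function that equals $1$ on $B(y,a)$, vanishes outside $B(y,a')$, and is linear in $|x-y|$ on the shell $S$ in between. The function $\varphi=\eta(x_j)\psi$ lies in $H^1_0(\bL)$. The eigenvalue equation gives the identity of quadratic forms
\[
\langle\varphi,(H_{\bL}-\lambda)\varphi\rangle=\int|\nabla\eta|^2\rho_j=(a'-a)^{-2}\int_S\rho_j .
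\]
Since $H_{\bL}\ge V_X(x_j)-\norm U_\infty$, the left side is at least $M_0\int_{B(y,a)}\rho_j$. By Lemma~\ref{lemshell} and the bound $|W|\le C_0$,
\[
\int W(x-y)\rho_j\,dx\ge c_0\int_S\rho_j-C_0\int_{B(y,a)}\rho_j\ge\bigl(c_0M_0(a'-a)^2-C_0\bigr)\int_{B(y,a)}\rho_j .
\]
The factor in parentheses equals $1$.
\end{proof}

\subsection{Proof of the Wegner estimate}

For the volume dependence when $n=1$ we need the following bound on the spectral shift function \cite[Theorem~2]{HKNSV}. Let $H_0$ be the Dirichlet restriction to a box in $\R^d$ of $-\Delta+V$, where $V\ge0$ is locally bounded. Let $w\ge0$ be bounded, with support of diameter at most $D$. Let $f$ be smooth and nondecreasing, with $f'$ compactly supported, $\int f'=1$, and $f=0$ on $[E',\infty)$. Then
\begin{equation}\label{ssf}
0\le\tr f(H_0+w)-\tr f(H_0)\le C_{d,D}\Bigl(e^{E'}+\bigl(\log(1+\norm{f'}_\infty)\bigr)^d\Bigr).
\end{equation}

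\begin{proof}[Proof of Theorem~\ref{thmW}]
\emph{Step 1: active sites.} Let $b=\lceil a\rceil+3$. We call the boxes $\Lambda_b(y)$, $y\in2b\Z^d$, \emph{cells}, and we call $y$ a \emph{site} if its cell lies in $\Lambda_q$. Write $X\cap\Lambda_q^+=X'\cup X''$ with independent Poisson processes $X',X''$ of intensity $\nu/2$. A site $y$ is \emph{active} if
\begin{enumerate}[(1)]
\item each ball $y+B_i$ contains exactly one point of $X'$, and
\item the points of $X''$ in the cell of $y$ produce a potential that is at least $M$ on $B(y,a')$.
\end{enumerate}
Since $u\ge0$ is continuous and not identically zero, (2) has positive probability. So the sites are active independently, with a fixed positive probability.

\emph{Step 2: every eigenfunction is seen by the active sites.} Let $r_1$ be a large constant. We use the scales $r=r_1,2r_1,4r_1,\dots,r_*$, where $r_*\le L$ will be chosen in Step~4. Call $x\in\Z^d\cap\overline{\Lambda_q}$ \emph{$r$-good} if there is an active site within distance $r$ of $x$, and the cells that meet $B(x,10r)$ contain at most $A_0r^d$ points of $X\cap\Lambda_q^+$. There are at least $cr^d$ sites within distance $r$ of $x$, and the number of points is a Poisson variable of mean at most $Cr^d$. Hence, for a suitable constant $A_0$,
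\begin{equation}\label{badprob}
\P_q\{x\text{ is not $r$-good}\}\le e^{-cr^d}.
\end{equation}
An active site $y$ is \emph{used at scale $r$} if within distance $r$ of $y$ there is an $r$-good point $x$ which, in case $r>r_1$, is not $\frac r2$-good.

Let $\psi$ be a normalized eigenfunction of $H_{\bL}$ with eigenvalue at most $E_++1$. Let $\rho=\rho_q$, and let $\tilde\rho$ be its extension to $\R^d$ by even reflection in the faces of $\Lambda_q$. If $y$ is used at scale $r$, then Proposition~\ref{propUCP} applies with $R=8r$ and gives
\begin{equation}\label{useUCP}
\int_{B(y,2r)}\tilde\rho\le K_r\int_{B(y,1)}\rho+e^{-8r}\int_{B(y,8r)}\tilde\rho,\qquad K_r=\exp\bigl(Cr^{1+d/2}\log r\bigr).
\end{equation}
Let $\mathcal B$ be the union of the boxes $\Lambda_1(x)$ over the points $x$ that are not $r_*$-good. Any other $x$ is good at some smallest scale $r$, and then $\Lambda_1(x)\subset B(y,2r)$ for a site $y$ that is used at scale $r$.

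We sum \eqref{useUCP} over all scales and all used sites. At scale $r$ each point lies in at most $Cr^d$ of the balls $B(y,8r)$, and these balls meet a bounded number of reflected copies of $\Lambda_q$. So the last terms add up to at most $\sum_rCr^de^{-8r}$, which is at most $\frac12$ if $r_1$ is large. Since $\int\rho=1$, we obtain
\begin{equation}\label{observe}
\frac12\le\sum_yc_y\int_{B(y,1)}\rho+\int_{\mathcal B}\rho,\qquad\text{where }c_y=\sum_rK_r\one\{y\text{ is used at scale }r\}.
\end{equation}
By \eqref{badprob},
\begin{equation}\label{cy}
\E_q\,c_y\le K_{r_1}+C\sum_{r_1<r\le r_*}r^dK_re^{-cr^d},\qquad\E_q|\mathcal B|\le CL^de^{-cr_*^d}.
\end{equation}

\emph{Step 3: averaging.} Choose a smooth nondecreasing $f$ with $f=-1$ on $(-\infty,E-2\eps]$, $f=0$ on $[E+2\eps,\infty)$, $f'\le1/\eps$, and $f'\ge1/(4\eps)$ on $[E-\eps,E+\eps]$. Let $F=\tr f(H_{\bL})$.

For an active site $y$, let $y+\xi_i$ be the point of $X'$ in $y+B_i$. Then $F$ is a $C^1$ function of $(\xi_1,\dots,\xi_k)$, and we put $\partial_yF=\sum_iv_i\cdot\nabla_{\xi_i}F$. Let $\psi_l$ be an orthonormal basis of eigenfunctions of $H_{\bL}$, with eigenvalues $\lambda_l$ and marginals $\rho_{l,j}$. By Lemma~\ref{lemmono},
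\[
\partial_yF=\sum_lf'(\lambda_l)\sum_{j=1}^n\int W(x-y)\rho_{l,j}(x)\,dx\ \ge\ \sum_lf'(\lambda_l)\int_{B(y,1)}\rho_{l,q}.
\]
We sum \eqref{observe} over the eigenfunctions with $|\lambda_l-E|\le\eps$ and use \eqref{heat}. This gives
\begin{equation}\label{pointwise}
\tfrac12\tr\one_{[E-\eps,E+\eps]}(H_{\bL})\le4\eps\sum_{y\text{ active}}c_y\,\partial_yF+CL^{(n-1)d}|\mathcal B| .
\end{equation}

Fix a site $y$. Condition on $X''$, on $X'$ outside the balls $y+B_i$, and on the numbers of points of $X'$ in these balls. These data determine which sites are active and how many points lie in each cell, so they determine $c_y$. If $y$ is active, then $(\xi_1,\dots,\xi_k)$ is conditionally uniform on the convex set $B_1\times\dots\times B_k$. Integrating along lines parallel to $(v_1,\dots,v_k)$, we see that the conditional expectation of $\partial_yF$ is at most $C\osc F$, where the oscillation is taken over this set.

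By \eqref{heat}, $\osc F\le CL^{nd}$. If $n=1$, we apply \eqref{ssf} with $w$ the potential of the $k$ moving impurities, and get $\osc F\le C|\log\eps|^d$. Let $\Theta=L^{nd}$ in general and $\Theta=|\log\eps|^d$ for $n=1$. Then \eqref{pointwise} and \eqref{cy} yield
\begin{equation}\label{almost}
\E_q\tr\one_{[E-\eps,E+\eps]}(H_{\bL})\le C\eps\,\Theta L^d\max_y\E_qc_y+CL^{nd}e^{-cr_*^d}.
\end{equation}

\emph{Step 4: the choice of $r_*$.} If $d\ge3$, then $1+\frac d2<d$, so $\E_qc_y\le C$ by \eqref{cy}. We let $r_*$ be the largest of the numbers $2^jr_1$ that does not exceed $L$.

If $d=2$, put $s=|\log\eps|$, and let $r_*$ be the largest of these numbers that does not exceed $\min\{L,c_1(s/\log s)^{1/2}\}$. If the constant $c_1$ is small, then $c_y\le\sum_rK_r\le C\eps^{-1/2}$. Moreover $e^{-cr_*^2}\le\omega_{c'}(\eps)+e^{-c'L^2}$ for some $c'>0$.

In both cases the theorem follows from \eqref{almost}. If there is no admissible $r_*$, then $L$ or $s$ is bounded, and the theorem follows from \eqref{heat} after enlarging $C$.
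\end{proof}

\section{Toolkit for the multiscale analysis}\label{sectool}

From now on $E_+=2$, and all energies satisfy $E\le2$.

\subsection{Deterministic estimates}

\begin{lemma}\label{lemGRI}
Let $\bL=\bL_L(\x)$ with $L\ge2$, let $E\notin\sigma(H_{\bL})$, and let $\phi\in L^2(\bL)\cap H^2_{\rm loc}(\bL)$ solve $(H^{(n)}-E)\phi=0$ in $\bL$. Then for every measurable $S\subset\bL_{L-1}(\x)$,
\[
\norm{\one_S\phi}\le C\norm{\one_SR_{\bL}(E)\Gamma}\,\norm{\Gamma\phi}.
\]
In particular, $\norm{\chi_{\x}\phi}\le C\,g_L(\x,E)\norm{\Gamma\phi}$.
\end{lemma}

\begin{proof}
Take a smooth cutoff $\eta$, with derivatives bounded independently of $L$, which equals $1$ on $\{\norm{\cdot-\x}\le L-\frac34\}$ and vanishes on $\{\norm{\cdot-\x}\ge L-\frac14\}$. Then $\eta\phi=-R_{\bL}(E)[\Delta,\eta]\phi$, and $[\Delta,\eta]\phi$ is supported in the boundary layer. The potential is at least $-\norm U_\infty$. Hence for any real cutoff $\tilde\eta$ supported in the layer, the equation gives
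\[
\norm{\nabla(\tilde\eta\phi)}^2\le\norm{|\nabla\tilde\eta|\phi}^2+(2+\norm U_\infty)\norm{\tilde\eta\phi}^2 .
\]
Taking $\tilde\eta=1$ on $\supp\nabla\eta$, we get $\norm{[\Delta,\eta]\phi}\le C\norm{\Gamma\phi}$.
\end{proof}

The next lemma is the Combes--Thomas estimate.

\begin{lemma}\label{lemCT}
If $H_{\bL_L(\x)}\ge E+\gamma$ with $\gamma>0$, then $g_L(\x,E)\le2\gamma^{-1}e^{-\sqrt{\gamma/2}\,(L-2)}$.
\end{lemma}

\begin{proof}
Let $f=\sqrt{\gamma/2}\,\norm{\cdot-\x}$. The real part of the form of $e^{-f}(H_{\bL}-E)e^f$ is $H_{\bL}-E-|\nabla f|^2\ge\gamma/2$. Hence $\norm{e^{-f}R_{\bL}(E)e^f}\le2/\gamma$, which gives the claim.
\end{proof}

The following lemma passes from one scale to the next.

\begin{lemma}\label{lemstep}
There is a constant $C_*$ with the following property. Let $L=Y(\ell+1)$ with integers $Y,\ell\ge2$. Let $m>0$ and $0<\delta\le\frac1{10}$, put $s=\delta m\ell$, and assume that $\delta Y\ge2$, $\delta\ell\ge1$ and $e^s\ge C_*L^{nd}$. Suppose that:
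\begin{enumerate}[(i)]
\item $\norm{R_{\bL_r(\x)}(E)}\le e^s$ for all integers $r$ with $\ell\le r\le L$.
\item For all but at most $\delta Y$ of the indices $i\in\{1,\dots,Y-1\}$, we have $g_\ell(\y,E)\le2e^{-m\ell}$ for every $\y\in\Z^{nd}$ with $\norm{\y-\x}=i(\ell+1)$.
\end{enumerate}
Then $\bL_L(\x)$ is $((1-5\delta)m,E)$-regular.
\end{lemma}

\begin{proof}
Let $\phi=R_{\bL_L(\x)}(E)\Gamma_L(\x)f$ with $\norm f=1$. Then $\norm\phi\le e^s$, and $\phi$ solves the homogeneous equation in $\bL_{L-1}(\x)$. The numbers $a_i=\|\one_{\bL_{i(\ell+1)-1}(\x)}\phi\|$, $i=1,\dots,Y$, increase with $i$.

Let $i$ be a nonexceptional index and $r=i(\ell+1)$. The layer $\Gamma_r(\x)$ is covered by the boxes $\bL_1(\y)$ with $\norm{\y-\x}=r$. We apply Lemma~\ref{lemGRI}, first to $\bL_r(\x)$ and then to the boxes $\bL_\ell(\y)$, and get
\[
a_i\le Ce^s\norm{\Gamma_r(\x)\phi}\le Ce^sL^{nd}e^{-m\ell}a_{i+1}\le e^{2s-m\ell}a_{i+1}.
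\]
Therefore $\norm{\chi_{\x}\phi}\le a_1\le\exp\bigl(s-(m\ell-2s)(Y-1-\delta Y)\bigr)$. The exponent is at most $-(1-4\delta)m\ell Y\le-(1-5\delta)mL$.
\end{proof}

\subsection{Partially and fully interactive boxes}

\begin{definition}
A box $\bL_L(\x)$ is partially interactive (PI) if $\{1,\dots,n\}$ splits into two nonempty sets such that $\norm{x_i-x_j}\ge2L+r_0+2$ whenever $i$ and $j$ lie in different sets. Otherwise it is fully interactive (FI).
\end{definition}

Let $L\ge r_0+2$. In an FI box we have $\norm{x_i-x_j}\le3nL$ for all $i,j$. So if $\bL_L(\x)$ and $\bL_L(\y)$ are FI and $\norm{\x-\y}\ge9nL$, then $\norm{x_i-y_j}\ge2L+2$ for all $i,j$. Consequently:
\begin{equation}\label{indep}
\begin{gathered}
\text{FI boxes of radius $L$ whose centers are at mutual distance}\\
\text{at least $9nL$ have independent Hamiltonians.}
\end{gathered}
\end{equation}

Given $\kappa\in(0,1]$, we define
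\[
P^{(n)}(L,m)=\sup_{\x\in\Z^{nd}}\ \sup_{E\le\cE_n+\kappa}\P\{g_L(\x,E)>e^{-mL}\}.
\]

\begin{lemma}\label{lemPI}
Let $\bL_L(\x)$ be a PI $n$-particle box, with $L\ge8$, $0<m\le\frac14$ and $E\le\cE_n+\kappa$. Then
\[
\P\{g_L(\x,E)>2e^{-mL}\}\le CL^{nd}\max_{n'<n}P^{(n')}(L,m).
\]
\end{lemma}

\begin{proof}
Write $\x=(\x',\x'')$ according to the splitting, with $n'$ and $n''$ particles. Then $H_{\bL}=H'\otimes1+1\otimes H''$, where $H'=H_{\bL_L(\x')}$ and $H''=H_{\bL_L(\x'')}$ are independent. At a point of the boundary layer of $\bL$, one of the two groups of particles is in its own boundary layer. Diagonalizing the Hamiltonian of the other group, we obtain
\[
g_L(\x,E)\le\sup_{\mu\in\sigma(H'')}g_L(\x',E-\mu)+\sup_{\lambda\in\sigma(H')}g_L(\x'',E-\lambda).
\]
Consider the first supremum. If $E-\mu\le\cE_{n'}-1$, then $g_L(\x',E-\mu)\le e^{-L/4}$ by Lemma~\ref{lemCT}. By \eqref{heat}, at most $CL^{nd}$ eigenvalues $\mu$ remain. They satisfy $\mu\ge\cE_{n''}$, so $E-\mu\le\cE_{n'}+\kappa$ by Proposition~\ref{propspec}. Conditionally on $H''$, each of them has $g_L(\x',E-\mu)>e^{-mL}$ with probability at most $P^{(n')}(L,m)$. The second supremum is treated in the same way.
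\end{proof}

\section{The initial step for the multiscale analysis}\label{secinit}

\begin{proposition}\label{propinit}
Given $N$, there is $c_2>0$ such that for all sufficiently large $L_0$, with $\kappa=c_2L_0^{-1/2}$ and $m_0=\frac12\sqrt\kappa$,
\[
P^{(n)}(L_0,m_0)\le e^{-L_0^{1/5}}\qquad\text{for }n=1,\dots,N .
\]
\end{proposition}

\begin{proof}
Cover $\Lambda_{L_0}(x_1)$ by a grid of cubes of side $t=L_0^{1/(2d+4)}$. Since $t^d\ge L_0^{1/4}$, with probability at least $1-e^{-L_0^{1/5}}$ each cube $Q$ contains a point of $X$ at distance at least $1$ from its boundary. Then $V_X\ge c$ on a ball $B\subset Q$ of fixed radius. If $\bar\phi$ is the mean of $\phi\in H^1(Q)$, then $|B|\,|\bar\phi|^2\le2\int_B|\phi|^2+2\int_Q|\phi-\bar\phi|^2$. Together with the Poincar\'e inequality this gives
\[
\int_Q|\phi|^2\le Ct^{d+2}\int_Q\bigl(|\nabla\phi|^2+V_X|\phi|^2\bigr).
\]
Summing over $Q$, we get $H^{(1)}_{\Lambda_{L_0}(x_1)}\ge cL_0^{-1/2}$. By Proposition~\ref{propspec}(iii), $H_{\bL_{L_0}(\x)}\ge\cE_n+2\kappa$ if $c_2$ is small. For $E\le\cE_n+\kappa$ and large $L_0$, Lemma~\ref{lemCT} now gives
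\[
g_{L_0}(\x,E)\le2\kappa^{-1}e^{-\sqrt{\kappa/2}\,(L_0-2)}\le e^{-m_0L_0}.\qedhere
\]
\end{proof}

\section{The multi-particle multiscale analysis}\label{secMSA}

Fix $N$ and a large $L_0$, and take $\kappa$ and $m_0$ from Proposition~\ref{propinit}. We define
\begin{gather*}
Y_k=\bigl\lceil e^{\sqrt{\log L_k}}\bigr\rceil,\qquad L_{k+1}=Y_k(L_k+1),\qquad\delta_k=(\log L_k)^{-2},\\
m_{k+1}=(1-5\delta_k)m_k,\qquad s_k=\delta_km_kL_k,\qquad J_k=\Bigl\lceil\frac{\delta_kY_k}{9N}\Bigr\rceil .
\end{gather*}
Then $\log L_{k+1}/\log L_k\to1$. Since $\log L_k\ge\log L_0+k$, the sum $\sum_k\delta_k$ is small when $L_0$ is large, and so $m_k\ge m_0/2$ for all $k$. As $m_0\ge cL_0^{-1/4}$, it follows that
\begin{equation}\label{sk}
\delta_ks_k\ge L_k^{2/3}\quad\text{for all }k,\qquad\text{and}\qquad\delta_ks_k=L_k^{1-o(1)}\quad\text{as }k\to\infty .
\end{equation}

\subsection{The single energy multiscale analysis}

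We write $P^{(n)}_k=P^{(n)}(L_k,m_k)$.

\begin{lemma}\label{lemrec}
If $L_0$ is large, then for all $k\ge0$ and $n\le N$,
\begin{equation}\label{rec}
P^{(n)}_{k+1}\le\bigl(L_{k+1}^CP_k^{(n)}\bigr)^{J_k}+L_{k+1}^C\Bigl(\max_{n'<n}P_k^{(n')}+e^{-\delta_ks_k}\Bigr),
\end{equation}
where the maximum is $0$ for $n=1$, and $C$ does not depend on $L_0$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lemstep} with $\ell=L_k$, $Y=Y_k$, $m=m_k$ and $\delta=\delta_k$. Its numerical hypotheses hold by \eqref{sk}. Since $s_k\le L_k$, Theorem~\ref{thmW} shows that hypothesis (i) fails with probability at most
\[
L_{k+1}^C\bigl(\omega_c(e^{-s_k})+e^{-cL_k^d}\bigr)\le2L_{k+1}^Ce^{-\delta_ks_k}.
\]
By Lemma~\ref{lemPI}, outside an event of probability $L_{k+1}^C\max_{n'<n}P^{(n')}_k$, all the PI boxes $\bL_\ell(\y)$ with $\norm{\y-\x}\le L_{k+1}$ satisfy $g_\ell(\y,E)\le2e^{-m_k\ell}$.

If hypothesis (ii) nevertheless fails, then more than $\delta_kY_k$ of the spheres $\norm{\y-\x}=i(\ell+1)$ contain the center of an FI box that is not $(m_k,E)$-regular. Taking every $9N$-th of these spheres, we find $J_k$ such boxes with centers at mutual distance at least $9N\ell$. By \eqref{indep} this has probability at most $(L_{k+1}^CP_k^{(n)})^{J_k}$.
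\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMSA}(i)]
We first show by induction on $k$ that
\begin{equation}\label{weak}
P_k^{(n)}\le\exp\bigl(-L_k^{\zeta_n}\bigr)\qquad\text{for all }k\ge0\text{ and }n\le N,\text{ where }\zeta_n=\tfrac1{5n}.
\end{equation}
For $k=0$ this follows from Proposition~\ref{propinit}. Assume it for $k$. The first term in \eqref{rec} is at most $\exp(-\frac12J_kL_k^{\zeta_n})$, and $J_k\ge8(L_{k+1}/L_k)^{1/5}$ if $L_0$ is large. So this term is at most $\frac12\exp(-L_{k+1}^{\zeta_n})$. For large $L_0$ the same bound holds for the second term, because $\zeta_{n'}>\zeta_n$ for $n'<n$, $\delta_ks_k\ge L_k^{2/3}$, and $\log L_{k+1}/\log L_k$ is close to $1$. This proves \eqref{weak}. From now on $L_0$ is fixed.

Next we show, by induction on $n$, that for every $\zeta<1$ we have $P_k^{(n)}\le e^{-L_k^\zeta}$ for all large $k$. Fix $\zeta$. By \eqref{sk} and the statement for $n'<n$ with a larger exponent, the second term in \eqref{rec} is at most $\frac12e^{-L_{k+1}^\zeta}$ for large $k$. Let $\pi_k=-\log P_k^{(n)}$. By \eqref{weak}, the first term is at most $\frac12e^{-J_k\pi_k/4}$. For large $k$ we also have $J_k\ge8(L_{k+1}/L_k)^\zeta$. Therefore
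\[
\frac{\pi_{k+1}}{L_{k+1}^\zeta}\ge\min\Bigl\{\frac{2\pi_k}{L_k^\zeta},\,1\Bigr\}\qquad\text{for large }k,
\]
and so $\pi_k\ge L_k^\zeta$ eventually. This proves (i) for every $m\le m_0/2$.
\end{proof}

\subsection{The energy interval multiscale analysis}

To pass to an interval without losing the exponential decay, we use the subharmonicity of the logarithm of the resolvent.

\begin{lemma}\label{lemsub}
There is an absolute constant $\theta\in(0,1)$ with the following property. Let $\phi\le0$ be subharmonic in a neighborhood of the closed unit disc, and let $A>0$. If $\phi\le-A$ on a subset of $[-\frac12,\frac12]$ of measure at least $\frac12$, then $\phi(0)\le-\theta A$.
\end{lemma}

\begin{proof}
The Poisson kernel of the upper half disc is bounded below, for boundary points in $[-\frac12,\frac12]$ and interior points on the arc $\{|z|=\frac12,\ \operatorname{Im}z\ge\frac14\}$. Hence $\phi\le-\theta'A$ on this arc, with an absolute constant $\theta'>0$. Now apply the mean value inequality on the circle $|z|=\frac12$.
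\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMSA}(ii)]
Let $\zeta<\beta<\tau<1$, $L=L_k$ and $\eta=e^{-L^\beta}$. Consider the set of $E\in[\cE_N-1,\cE_N+\kappa]$ for which $g_L(\x,E)>e^{-m_0L/2}$. By the single energy estimate and Fubini's theorem, its expected measure is at most $2e^{-L^\tau}$. So, outside an event of probability $4e^{-L^\tau}/\eta$, its measure is at most $\eta/2$.

Suppose that this is the case. Let $E\in[\cE_N,\cE_N+\frac\kappa2]$ with $\dist(E,\sigma(H_{\bL_L(\x)}))\ge2\eta$. Then Lemma~\ref{lemsub} applies to
\[
\phi(z)=\log\norm{\chi_{\x}R_{\bL_L(\x)}(E+\eta z)\Gamma}-L^\beta,
\]
with $A=m_0L/2$. For large $k$ it gives $g_L(\x,E)\le e^{-mL}$, where $m=\theta m_0/4$. The same argument applies to $\y$.

So, outside an event of probability $8e^{-L^\tau}/\eta$, both boxes can be nonregular at $E$ only if $E$ is within $2\eta$ of both spectra. By Corollary~\ref{corW}, such an $E$ exists with probability at most $L^C\exp(-cL^\beta/\log L)$. For large $k$ the sum of the two probabilities is at most $e^{-L^\zeta}$.
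\end{proof}

\section{From the multiscale analysis to localization}\label{secloc}

We prove Theorem~\ref{thmloc} with $E_N=\cE_N+\kappa/2$ and $M_N=m/8$. Let $\Omega_k(\x,\y)$ be the event described in Theorem~\ref{thmMSA}(ii).

\begin{proof}[Proof of Theorem~\ref{thmloc}(ii)]
The quantities to be estimated are at most $1$, so we may assume that $D=d_H(\x,\y)$ is large. Let $L=L_k$ be the largest scale with $2L+2\le D$. Then $L=D^{1-o(1)}$. Since the exponent in Theorem~\ref{thmMSA} is arbitrary, the complement of $\Omega_k(\x,\y)$ has probability at most $e^{-D^\zeta}$. We now work on $\Omega_k(\x,\y)$.

If $\phi,\psi\in\ker(H-E)$ are normalized and $E\in I_N$, then Lemma~\ref{lemGRI} gives $\norm{\chi_{\x}\phi}\norm{\chi_{\y}\psi}\le Ce^{-mL}$. This proves \eqref{corr}.

Let $S=\bL_L(\x)\cup\bL_L(\y)$, let $\bL\supset S$ be a large box, and let $\psi_l$ be an orthonormal basis of eigenfunctions of $H_{\bL}$, with eigenvalues $\lambda_l$. If $\lambda_l\in I_N$, then $\norm{\chi_{\x}\psi_l}\norm{\chi_{\y}\psi_l}\le Ce^{-mL}\norm{\one_S\psi_l}^2$ by Lemma~\ref{lemGRI}. Hence, if $|f|\le1$ and $f$ vanishes on $[E_N,\infty)$, then \eqref{heat} gives
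\[
\norm{\chi_{\x}f(H_{\bL})\chi_{\y}}\le Ce^{-mL}\sum_{\lambda_l\in I_N}\norm{\one_S\psi_l}^2\le CL^{Nd}e^{-mL}.
\]
For continuous $f$ this bound passes to $H$, by strong resolvent convergence as $\bL\uparrow\R^{Nd}$. It is preserved under pointwise limits of $f$, so it holds for all Borel functions with $|f|\le1$ that vanish on $[E_N,\infty)$. This proves \eqref{dynloc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmloc}(i)]
By \eqref{dynloc} and the bound $d_H(\x,\y)\ge\norm\x-\norm\y$, almost surely
\[
\sum_{\x\in\Z^{Nd}}\sup_t\norm{\chi_{\x}e^{-itH}\one_{I_N}(H)\chi_{\y}}<\infty\qquad\text{for every }\y .
\]
By the RAGE theorem, the spectrum in $I_N$ is pure point.

For the decay of eigenfunctions we argue as in \cite{vDK}. By the Borel--Cantelli lemma, almost surely, for every $\x\in\Z^{Nd}$ and all large $k$, the event $\Omega_k(\x,\y)$ occurs for all $\y$ with $3L_k\le\norm\y\le9L_{k+1}$. Let $E\in I_N$ be an eigenvalue. Pick an eigenfunction $\psi_0$ and a point $\x$ with $\chi_{\x}\psi_0\neq0$. By Lemma~\ref{lemGRI}, the box $\bL_{L_k}(\x)$ is not $(m,E)$-regular for large $k$. So for $k\ge k_0(X,E)$ all the boxes $\bL_{L_k}(\y)$ with $3L_k\le\norm\y\le9L_{k+1}$ are $(m,E)$-regular. For such $\y$ and any normalized $\psi\in\ker(H-E)$, Lemma~\ref{lemGRI} gives
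\[
\norm{\chi_{\y}\psi}\le e^{-mL_k/2}\max_{\norm{\y'-\y}=L_k}\norm{\chi_{\y'}\psi}.
\]
If $6L_k\le\norm\y\le6L_{k+1}$, we can iterate this $\lfloor\norm\y/(2L_k)\rfloor$ times, and we get $\norm{\chi_{\y}\psi}\le e^{-m\norm\y/8}$. This proves (a).

The last bound is uniform over normalized $\psi\in\ker(H-E)$. So there is a bounded set $S$ with $\norm{\one_S\psi}^2\ge\frac12$ for all such $\psi$. By \eqref{heat}, $\dim\ker(H-E)\le2\tr(\one_S\one_{\{E\}}(H))<\infty$. This proves (b).
\end{proof}

\appendix

\section{The almost-sure spectrum of the $n$-particle Poisson Hamiltonian}\label{appspec}

\begin{proposition}\label{propspec}
\begin{enumerate}[(i)]
\item Almost surely $\sigma(H^{(n)})=[\cE_n,\infty)$.
\item $\cE_1=0$ and $\cE_{n'+n''}\le\cE_{n'}+\cE_{n''}$.
\item For every box, $H_{\bL_L(\x)}\ge\cE_n+\frac1n\inf\sigma\bigl(H^{(1)}_{\Lambda_L(x_1)}\bigr)$.
\end{enumerate}
\end{proposition}

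\begin{proof}
Let $D=\{(t,\dots,t):t\in\R^d\}\subset\R^{nd}$. The interaction is invariant under translations by $D$, so
\[
-\Delta+U=-\Delta_D+(-\Delta_{D^\perp}+U).
\]
The first term has spectrum $[0,\infty)$. Hence the second has lowest spectral point $\cE_n$, and $\sigma(-\Delta+U)=[\cE_n,\infty)$.

(i) We have $H^{(n)}\ge\cE_n$. Every $\lambda\ge\cE_n$ has a Weyl sequence for $-\Delta+U$ in $C_c^\infty$. Almost surely there are arbitrarily large balls without points of $X$. We can therefore translate each element of the sequence along $D$ into a region where $\sum_jV_X(x_j)$ vanishes.

(ii) Use products of compactly supported trial functions, translated so far apart that the two groups of particles do not interact.

(iii) For $\phi\in C_c^\infty(\bL_L(\x))$ we have $|\nabla_D\phi|^2=\frac1n|\sum_j\nabla_j\phi|^2$. Since $V_X\ge0$,
\[
\langle\phi,(H_{\bL}-\cE_n)\phi\rangle\ge\frac1n\int\Bigl(\Bigl|\sum_j\nabla_j\phi\Bigr|^2+V_X(y_1)|\phi|^2\Bigr)d\y .
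\]
In the coordinates $(y_1,y_2-y_1,\dots,y_n-y_1)$, the operator $\sum_j\nabla_j$ is the gradient in $y_1$. For fixed differences, $\phi$ is a function of $y_1$ supported in $\Lambda_L(x_1)$. This gives (iii).
\end{proof}

\section{A unique continuation principle for Poisson potentials}\label{appUCP}

The following Carleman estimate involves the gradient of the potential only through a radial integral. A high peak of the potential is therefore paid for once, and not at every radius.

\begin{lemma}\label{lemCarl}
Let $R\ge1$ and $\tau\ge R+2$. Let $K\ge1$ be a Lipschitz function on $[0,R+1]$ with $|K'|\le K$. For $0<r\le R$ set
\[
\sigma(r)=\Bigl(\tau^2+2\int_r^{R+1}s^2K(s)\,ds\Bigr)^{1/2},\qquad\Phi(r)=\int_r^R\sigma(s)\,\frac{ds}s .
\]
Let $V\ge0$ be Lipschitz on $B(0,R)$, with $|\nabla V(x)|\le K(|x|)$ almost everywhere. Then for every $w\in H^2$ with compact support in $B(0,R)\setminus\{0\}$, writing $r=|x|$,
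\begin{equation}\label{carl}
\frac\tau R\norm{re^{\Phi}w}^2\le\norm{re^{\Phi}(-\Delta+V)w}^2 .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $w$ smooth. Put $t=\log r$, and let dots denote derivatives in $t$. The function $f=r^{(d-2)/2}w$ takes values in $L^2(\mathbb S^{d-1})$, and
\[
r^{(d+2)/2}(\Delta-V)w=\ddot f-Af,\qquad A=-\Delta_{\mathbb S^{d-1}}+\tfrac{(d-2)^2}4+r^2V .
\]
Since $V\ge0$, we have $\dot A=2r^2V+r^3\partial_rV\ge-r^3K$.

The weight satisfies $\dot\Phi=-\sigma$ and $\ddot\Phi=r^3K/\sigma>0$. From $|K'|\le K$ we get $\sigma^2\ge2\int_r^{r+1}s^2K\ge r^2K(r)$. Hence
\begin{equation}\label{third}
\frac{|\dddot\Phi|}{\ddot\Phi}=\Bigl|3+\frac{rK'}K+\frac{r^3K}{\sigma^2}\Bigr|\le3+2r\le2\sigma .
\end{equation}

Let $h=e^\Phi f$. Then $e^\Phi(\ddot f-Af)=Sh+Th$, where
\[
Sh=\ddot h+(\sigma^2-A)h,\qquad Th=-2\dot\Phi\dot h-\ddot\Phi h .
\]
Integration by parts gives
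\[
2\operatorname{Re}\int\langle Sh,Th\rangle\,dt=\int\Bigl(4\ddot\Phi\|\dot h\|^2+2\dddot\Phi\operatorname{Re}\langle\dot h,h\rangle+4\sigma^2\ddot\Phi\norm h^2+2\sigma\langle h,\dot Ah\rangle\Bigr)dt .
\]
By \eqref{third}, the second term is at most $4\ddot\Phi\|\dot h\|^2+\sigma^2\ddot\Phi\norm h^2$ in absolute value. Therefore
\[
\int\norm{Sh+Th}^2dt\ge\int\bigl(3\sigma^2\ddot\Phi-2\sigma r^3K\bigr)\norm h^2dt=\int\sigma r^3K\norm h^2dt\ge\frac\tau R\int r^4\norm h^2dt .
\]
In the original variables this is \eqref{carl}.
\end{proof}

We apply Lemma~\ref{lemCarl} in the variable $x_q$ alone. The boundary of the box is removed by reflection, as in \cite{GK2,KN}. Let $\mathcal G$ be the group generated by the reflections in the faces of $\Lambda_q$. Let $\pi:\R^d\to\overline{\Lambda_q}$ be the folding map, given by $\pi x=g^{-1}x$ for $x\in g\overline{\Lambda_q}$, $g\in\mathcal G$. It is $1$-Lipschitz.

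\begin{proposition}\label{propUCP}
Given $A_0$ and $E_+$, there are constants $R_1$ and $C$ with the following property. Let $\bL=\bL_L(\x)$ and $H_{\bL}\psi=\lambda\psi$ with $\lambda\le E_++1$. Let $\rho$ be the $q$-th marginal of $|\psi|^2$, and $\tilde\rho=\rho\circ\pi$. Suppose that $B(y,1)\subset\Lambda_q$, that $R_1\le R\le8L$, and that $B(y,R+1)$ contains at most $A_0R^d$ points of $X\cap\Lambda_q^+$. Then
\[
\int_{B(y,R/4)}\tilde\rho\le\exp\bigl(CR^{1+d/2}\log R\bigr)\int_{B(y,1)}\rho+e^{-R}\int_{B(y,R)}\tilde\rho .
\]
\end{proposition}

\begin{proof}
Let $H'=\sum_{j\neq q}(-\Delta_j+V_X(x_j))\ge0$, with Dirichlet boundary condition on $\prod_{j\ne q}\Lambda_L(x_j)$, and let $\mu_i\ge0$ be its eigenvalues. We expand $\psi$ and $(\lambda-U)\psi$ in an orthonormal basis of eigenfunctions of $H'$, and call the coefficients $\psi_i(x)$ and $f_i(x)$, $x\in\Lambda_q$. (If $n=1$ there is a single term, with $\mu_i=0$.) We extend $\psi_i$ and $f_i$ to $\R^d$ by odd reflection and put $\widetilde V=V_X\circ\pi$. Then $\psi_i\in H^2_{\rm loc}$ and
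\begin{equation}\label{coeff}
(-\Delta+\widetilde V+\mu_i)\psi_i=f_i,\qquad\sum_i|\psi_i|^2=\tilde\rho,\qquad\sum_i|f_i|^2\le A^2\tilde\rho,
\end{equation}
where $A=E_++1+2\norm U_\infty$.

Let $\mathcal P$ be the set of pairs $(g,\xi)$ such that $g\in\mathcal G$, the cube $g\Lambda_q$ meets $B(y,R)$, and $\xi\in X\cap\Lambda_q^+\cap B(y,R+1)$. Since $R\le8L$, we have $\#\mathcal P\le CR^d$. Define
\[
K(r)=1+e\norm{\nabla u}_\infty\sum_{(g,\xi)\in\mathcal P}\exp\Bigl(-\bigl|r-|g\xi-y|\bigr|\Bigr).
\]
Let $x\in B(y,R)\cap g\Lambda_q$. If $\xi\in X$ contributes to $\nabla\widetilde V(x)$, then $|\pi x-\xi|<1$, so $(g,\xi)\in\mathcal P$ and $|x-g\xi|<1$. Thus $|\nabla\widetilde V(x)|\le K(|x-y|)$ almost everywhere in $B(y,R)$. Moreover $|K'|\le K$ and $\int_0^{R+1}K\le CR^d$. With $\tau=(2A^2+2)R$, the function $\sigma$ of Lemma~\ref{lemCarl} therefore satisfies
\begin{equation}\label{sigmabound}
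\tau\le\sigma\le CR^{1+d/2}.
\end{equation}

Write $r=|x-y|$. Let $\eta$ be a smooth radial cutoff, with derivatives bounded independently of $R$, which equals $1$ for $\frac12\le r\le\frac R2$ and vanishes for $r\le\frac14$ and for $r\ge\frac R2+1$. We apply \eqref{carl}, centered at $y$, to $w=\eta\psi_i$ and the potential $\widetilde V+\mu_i$, and we sum over $i$. By \eqref{coeff} and the choice of $\tau$, the terms $\eta f_i$ are absorbed into the left side. This leaves
\[
\int r^2e^{2\Phi}\eta^2\tilde\rho\le\int r^2e^{2\Phi}\sum_i\bigl|[\Delta,\eta]\psi_i\bigr|^2 .
\]
Since $\widetilde V+\mu_i\ge0$, equation \eqref{coeff} gives, for any real cutoff $\tilde\eta$,
\[
\sum_i\int|\nabla(\tilde\eta\psi_i)|^2\le\int\bigl(|\nabla\tilde\eta|^2+A\tilde\eta^2\bigr)\tilde\rho .
\]
We use this on the two shells where $\nabla\eta\neq0$. As $\Phi$ is decreasing, we obtain
\[
\tfrac14e^{2\Phi(R/4)}\int_{1/2\le r\le R/4}\tilde\rho\le Ce^{2\Phi(1/4)}\int_{B(y,1)}\rho+CR^2e^{2\Phi(R/2)}\int_{B(y,R)}\tilde\rho .
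\]
By \eqref{sigmabound},
\[
\Phi(\tfrac14)-\Phi(\tfrac R4)\le CR^{1+d/2}\log R\qquad\text{and}\qquad\Phi(\tfrac R4)-\Phi(\tfrac R2)\ge\tau\log2\ge2R\log2 .
\]
The proposition follows for $R\ge R_1$, after adding the integral over $B(y,\frac12)$ to both sides.
\end{proof}

\begin{thebibliography}{HKNSV}

\bibitem[AW]{AW} M. Aizenman and S. Warzel, Localization bounds for multiparticle systems. Comm. Math. Phys. \textbf{290} (2009), 903--934.

\bibitem[Ba]{Ba} L. Bakri, Quantitative uniqueness for Schr\"odinger operator. Indiana Univ. Math. J. \textbf{61} (2012), 1565--1580.

\bibitem[BK]{BK} J. Bourgain and C. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension. Invent. Math. \textbf{161} (2005), 389--426.

\bibitem[BKl]{BKl} J. Bourgain and A. Klein, Bounds on the density of states for Schr\"odinger operators. Invent. Math. \textbf{194} (2013), 41--72.

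\bibitem[Ch1]{Ch1} V. Chulaevsky, From fixed-energy localization analysis to dynamical localization: an elementary path. J. Stat. Phys. \textbf{154} (2014), 1391--1429.

\bibitem[Ch2]{Ch2} V. Chulaevsky, Efficient localization bounds in a continuous multi-particle Anderson model with long-range interaction. arXiv:1407.4671.

\bibitem[CBS]{CBS} V. Chulaevsky, A. Boutet de Monvel and Y. Suhov, Dynamical localization for a multi-particle model with an alloy-type external random potential. Nonlinearity \textbf{24} (2011), 1451--1472.

\bibitem[CS]{CS} V. Chulaevsky and Y. Suhov, Multi-particle Anderson localisation: induction on the number of particles. Math. Phys. Anal. Geom. \textbf{12} (2009), 117--139.

\bibitem[CH]{CH} J.-M. Combes and P. D. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions. J. Funct. Anal. \textbf{124} (1994), 149--180.

\bibitem[DK]{vDK} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model. Comm. Math. Phys. \textbf{124} (1989), 285--299.

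\bibitem[ETV]{ETV} A. Elgart, M. Tautenhahn and I. Veseli\'c, Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method. Ann. Henri Poincar\'e \textbf{12} (2011), 1571--1599.

\bibitem[FW]{FW} M. Fauser and S. Warzel, Multiparticle localization for disordered systems on continuous space via the fractional moment method. Rev. Math. Phys. \textbf{27} (2015), 1550010.

\bibitem[GHK]{GHK} F. Germinet, P. D. Hislop and A. Klein, Localization for Schr\"odinger operators with Poisson random potential. J. Eur. Math. Soc. \textbf{9} (2007), 577--607.

\bibitem[GK1]{GK1} F. Germinet and A. Klein, Bootstrap multiscale analysis and localization in random media. Comm. Math. Phys. \textbf{222} (2001), 415--448.

\bibitem[GK2]{GK2} F. Germinet and A. Klein, A comprehensive proof of localization for continuous Anderson models with singular random potentials. J. Eur. Math. Soc. \textbf{15} (2013), 53--143.

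\bibitem[HKNSV]{HKNSV} D. Hundertmark, R. Killip, S. Nakamura, P. Stollmann and I. Veseli\'c, Bounds on the spectral shift function and the density of states. Comm. Math. Phys. \textbf{262} (2006), 489--503.

\bibitem[Kl]{Kl} A. Klein, Unique continuation principle for spectral projections of Schr\"odinger operators and optimal Wegner estimates for non-ergodic random Schr\"odinger operators. Comm. Math. Phys. \textbf{323} (2013), 1229--1246.

\bibitem[KN]{KN} A. Klein and S. T. Nguyen, Bootstrap multiscale analysis and localization for multi-particle continuous Anderson Hamiltonians. J. Spectr. Theory \textbf{5} (2015), 399--444; arXiv:1311.4220.

\bibitem[KLNS]{KLNS} F. Klopp, M. Loss, S. Nakamura and G. Stolz, Localization for the random displacement model. Duke Math. J. \textbf{161} (2012), 587--621.

\bibitem[Ku]{Ku} I. Kukavica, Quantitative uniqueness for second-order elliptic operators. Duke Math. J. \textbf{91} (1998), 225--240.

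\bibitem[LLZ]{LLZ} L. Li, S. Liu and L. Zhang, Localization near the edge for the lattice Anderson--Bernoulli model on general dimension. arXiv:2609.30209.

\bibitem[NTTV]{NTTV} I. Naki\'c, M. T\"aufer, M. Tautenhahn and I. Veseli\'c, Scale-free unique continuation principle for spectral projectors, eigenvalue-lifting and Wegner estimates for random Schr\"odinger operators. Anal. PDE \textbf{11} (2018), 1049--1081.

\bibitem[PF]{PF} L. Pastur and A. Figotin, \emph{Spectra of Random and Almost-Periodic Operators}. Springer, Berlin, 1992.

\bibitem[RV]{RV} C. Rojas-Molina and I. Veseli\'c, Scale-free unique continuation estimates and applications to random Schr\"odinger operators. Comm. Math. Phys. \textbf{320} (2013), 245--274.

\bibitem[St]{St} G. Stolz, Localization for random Schr\"odinger operators with Poisson potential. Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{63} (1995), 297--314.

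\end{thebibliography}

\end{document}
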